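\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathrm S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Poly}{Poly}

\begin{document}
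\title{Spherical averages without mixing and the Boltzmann--Grad limit for Meyer sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that large spheres have a limit distribution in the space of marked lattices for \emph{every} stationary ergodic marking of a lattice or a cut-and-project set. No mixing is assumed. Almost surely, the convergence holds for all but a vanishing proportion of the centers, and the only correlations that survive in the limit are those carried by nilsystems. We deduce that the entire trajectory of the Lorentz gas converges in the Boltzmann--Grad limit for almost every realization of any ergodic random Meyer set, in any dimension $d\ge2$ and with arbitrarily correlated defects. The limit is a random flight driven by a Markov chain. The main step is a rigidity theorem for random marked lattices that are invariant under shears.
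\end{abstract}

\section{Introduction}

Take a locally finite set $\cP\subset\R^d$, rotate it at random about one of its points, and apply the matrix $D_r=\mathrm{diag}(r^{d-1},r^{-1},\dots,r^{-1})$. The law of the resulting set is a spherical average in a space of point sets. Its behavior as $r\to0$ governs the Lorentz gas with scatterers of radius $r$ centered at $\cP$. Convergence of the Lorentz gas in this limit, the Boltzmann--Grad limit, is known for Poisson configurations \cite{BBS} and for lattices \cite{MS1,MS2}; see also \cite{CG}. Marklof and Str\"ombergsson \cite{MS4} derive it in general from a hypothesis of spherical equidistribution. This hypothesis has been verified for regular Euclidean model sets \cite{MS3,MS4} and for finite unions of lattices \cite{PS}, and there is an adelic equidistribution theorem in \cite{EB}. In all these deterministic examples the spheres lie in a homogeneous space, where Ratner's theory applies.

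Marklof and Vinogradov \cite{MV} left the homogeneous setting by marking the points of a lattice with a random field. They proved spherical equidistribution when the field is strongly mixing at a suitable rate, and obtained the law of the first free path in a crystal with defects. Mixing makes the marks independent in the limit. Without it, one has to control multiple correlations of the field along a very sparse set of tuples of lattice points. Fr\k{a}czyk and Machado \cite{FM} have recently shown that Host--Kra theory governs such correlations for random subsets of $\Z^d$ that are invariant under $\SL(d,\Z)\ltimes\Z^d$, $d\ge3$. A general stationary field has no such symmetry.

In this paper we treat all stationary ergodic fields, replace the lattice by an arbitrary Meyer set, and follow the particle through all its collisions. Recall that a Meyer set is a relatively dense set $\cP$ for which $\cP-\cP$ is uniformly discrete. Theorem \ref{thm:lorentz} and Lemma \ref{lem:meyer} give the following.

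\medskip
\emph{For every ergodic stationary random Meyer set in $\R^d$, $d\ge2$, the Lorentz process converges almost surely, in the Boltzmann--Grad limit, to a random flight driven by a Markov chain. The same holds with any jointly ergodic field of vacancies and of displacements of size $O(r)$.}
\medskip

This covers crystals and quasicrystals with arbitrary long-range correlations between the defects, almost every model set with a given bounded measurable window of positive measure, and the control points of almost every tiling in a primitive self-similar tiling space with finite local complexity and Pisot expansion factor \cite{LS}. The underlying equidistribution result is Main Theorem \ref{thm:main}. It shows in particular that weak mixing alone makes the marks of a lattice independent in the limit.

The idea of the proof is as follows. Every limit of spherical averages about random centers is invariant under shears. For $d=2$ it is thus a stationary line process, of the kind studied by Kallenberg \cite{Ka}. Suppose that a marking with vanishing Host--Kra seminorms leaves a non-zero correlation in such a limit. By maximizing this correlation we produce a new marking that nearly solves a smooth equation. The linearization of the equation is Hilbert--Schmidt, uniformly over all scales, and so a window of size $X$ carries only $X^{O(1)}$ essentially different solutions. This step is in the spirit of Kleiner's argument for harmonic functions \cite{Kl}. On the other hand, the inverse theorem for the Gowers norms \cite{GTZ} allows us to arrange that the new marking behaves like independent noise along every lattice line. The two properties are incompatible. What remains are markings by nilsystems, to which Shah's theorem \cite{Sh} applies.

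We do not prove almost sure equidistribution about one prescribed center, which \cite{MV} does under its mixing assumption. We obtain it in probability, and almost surely for most centers. The hypothesis of \cite{MS4} is therefore not available, and we show directly that this weaker form suffices for the Lorentz gas.

Section \ref{sec:setting} represents Meyer sets as marked lattices, and Section \ref{sec:nil} treats markings by nilsystems. Section \ref{sec:shear} contains the rigidity theorem, and Section \ref{sec:main} the equidistribution theorem for general markings. The Lorentz gas is the subject of Section \ref{sec:lorentz}.

\section{Meyer sets and marked lattices}\label{sec:setting}

Fix $d\ge2$, $m\ge0$ and $n=d+m$. We write points of $\R^n$ as row vectors $p=(x,y,w)\in\R\times\R^{d-1}\times\R^m$ and put $\pi(p)=(x,y)$. The group $G_0=\SL(d,\R)$ acts from the right on the first $d$ coordinates.

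A \emph{marked model set} is specified by the following data:
\begin{enumerate}
\item[(a)] an ergodic measure-preserving action $T$ of $\Z^d$ on a standard probability space $(\Omega,\nu)$;
\item[(b)] a lattice $\cL\subset\R^n$ of covolume one on which $\pi$ is injective, and a surjective homomorphism $k\colon\cL\to\Z^d$ whose kernel is mapped by $w$ isomorphically onto $\Z^m$;
\item[(c)] a measurable map $\theta\colon\Omega\to(0,1)^m$ with $\theta(T^p\omega)\equiv\theta(\omega)+w(p)\bmod\Z^m$ for $p\in\cL$, where $T^p:=T^{k(p)}$.
\end{enumerate}
The \emph{sites} are the points of
\[
\cS(\omega)=\{p\in\cL:\theta(\omega)+w(p)\in(0,1)^m\},
\]
and the site $p$ carries the mark $T^p\omega$. The map $k\colon\cS(\omega)\to\Z^d$ is a bijection, and $\cS(T^p\omega)=\cS(\omega)-p$ for every site $p$. Given a measurable $a\colon\Omega\to\{0,1\}$ with $\int a\,d\nu>0$ and a bounded measurable $z\colon\Omega\to\R^d$, the scatterers will be centered at
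\begin{equation}\label{eq:scatterers}
\cP_r(\omega)=\{\pi(p)+rz(T^p\omega):p\in\cS(\omega),\ a(T^p\omega)=1\}.
\end{equation}
For $m=0$ this is the defect lattice of \cite{MV}, with an arbitrary stationary ergodic field.

\begin{lemma}\label{lem:meyer}
After a dilation and a translation, every ergodic stationary random Meyer set is of the form \eqref{eq:scatterers} with $z=0$. Any jointly stationary and ergodic marking of it can be taken to be a function of $T^p\omega$.
\end{lemma}

\begin{proof}
By ergodicity, the locally finite set $\cP-\cP$ is almost surely constant. It generates a free abelian group $\cL$ of finite rank $n$. Let $\pi\colon\cL\otimes\R\to\R^d$ be the natural map. The address map of a Meyer set is linear up to a bounded error \cite[Theorem 3.1]{La}. This means that there is a linear projection $w\colon\cL\otimes\R\to\ker\pi$ which is bounded on $\cP-\cP$. Fix coordinates on $\ker\pi$. For $q\in\cP$, let $-w_\cP(q)$ be the center of the smallest closed box containing $w(\cP-q)$. Then $w_\cP$ is uniformly bounded and equivariant under translations, and $w_\cP(q)-w_\cP(q')=w(q-q')$.

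Since $m=n-d<n$, primitive $m$-tuples of vectors of $\cL$ occur in all large dilates of any open set of $m$-tuples. Choose one whose image under $w$ spans a parallelepiped which, when centered at $0$, contains a neighborhood of the range of $w_\cP$. Take this image as the new basis of $\ker\pi$, and let $k$ be the quotient map by the tuple. Extend $w_\cP$ affinely to the coset $\cP+\cL$, and add a constant close to $(\frac12,\dots,\frac12)$ to obtain $\theta$. For a generic constant, $\theta$ almost surely avoids the boundary of $(0,1)^m$. The points of $\cP+\cL$ with $\theta\in(0,1)^m$ form a stationary point process that contains $\cP$. Moving the origin from one of these points to another defines, via $k$, an ergodic action of $\Z^d$ preserving the Palm measure $\nu$. A dilation normalizes the covolume.
\end{proof}

We realize $\Omega$ as a compact metric space on which $a$ and $z$ are continuous; $T$ need not be continuous. Put $Y=\Omega\sqcup\{*\}$. Functions on $\Omega$ are extended by $0$ at $*$. As in \cite{MV}, a \emph{marked lattice} is a pair $(L,\eta)$, where $L\subset\R^n$ is a lattice of covolume one and $\eta\colon L\to Y$. These pairs form the space $\SL(n,\Z)\backslash(\SL(n,\R)\times Y^{\Z^n})$, a bundle with compact fibers over the space of lattices. Let $\cX$ be the closed subspace on which $\eta(0)\ne*$, and $\eta(p)=*$ whenever $|w(p)|_\infty>1$. Let $\Xi(\omega)\in\cX$ be the lattice $\cL$, with the mark $T^p\omega$ at each site $p$ and $*$ elsewhere.

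Let $\Sph$ be the unit sphere in $\R^d$, with surface measure $dv$. Fix a map $K\colon\Sph\to\mathrm{SO}(d)$ with $vK(v)=e_1$ that is smooth except at one point. For an absolutely continuous probability measure $\lambda$ on $\Sph$, the \emph{spherical average} of $F\colon\cX\to\R$ is
\begin{equation}
P_r^\omega F=\int_\Sph F\big(\Xi(\omega)K(v)D_r\big)\,\lambda(dv).
\end{equation}

On the sites, $\pi(p)$ differs by a bounded amount from a volume-preserving linear function of $k(p)$. So for bounded measurable $g$ and almost every $\omega$, the ergodic theorem gives
\begin{equation}\label{eq:ergodic}
r^{d(d-1)}\sum_{p\in\cS(\omega)}\chi\big(r^{d-1}\pi(p)\big)\,g(T^p\omega)\to\int_{\R^d}\chi\int_\Omega g\,d\nu\qquad(\chi\in C_c(\R^d)).
\end{equation}
For a uniformly bounded family $(g_r)$ of functions on $\Omega$, let $\dens(g_r)$ be the least $c$ such that, for almost every $\omega$ and all $R\ge1$,
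\begin{equation}
\limsup_{r\to0}\ r^{d(d-1)}\sum_{p\in\cS(\omega),\ |\pi(p)|\le Rr^{1-d}}|g_r(T^p\omega)|\le cR^d.
\end{equation}
We say that $g_r\to0$ \emph{in density} if $\dens(g_r)=0$. By \eqref{eq:ergodic}, $\dens(g)\asymp\|g\|_1$ when $g$ does not depend on $r$. Applying this to $\sup_{r<r_0}|g_r|$ shows that convergence almost everywhere implies convergence in density. By Fatou's lemma and stationarity, $\limsup\|g_r\|_1\ll\dens(g_r)$.

\begin{lemma}\label{lem:count}
Fix $b\ge1$, and let $Z_b=\{|x|,|y|,|w|\le b\}$.
\begin{enumerate}
\item[(i)] For $p\in\cL\setminus\{0\}$, the set of $v$ with $pK(v)D_r\in Z_b$ has measure $O_b((r/|\pi(p)|)^{d-1})$. If we also require $|x(pK(v)D_r)|\le\delta$, the sum of these measures over $p$ is $O_b(\delta+r^d)$.
\item[(ii)] We have $\dens(g_r^*)\ll_b\dens(g_r)$, where
\[
g_r^*(\omega)=\sum_{p\in\cS(\omega),\ 0<|\pi(p)|\le br^{1-d}}\Big(\frac r{|\pi(p)|}\Big)^{d-1}|g_r(T^p\omega)|.
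\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the line $\R v$ passes within $br$ of $\pi(p)$, which gives the first bound. The set $\{\pi(p):p\in\cL,\ |w(p)|\le b\}$ is uniformly discrete. Hence the sum of $|q|^{1-d}$ over its points with $0<|q|\le\rho$ is $O_b(\rho)$. This proves the second bound, and also (ii) after an exchange of the two sums.
\end{proof}

\section{Spherical averages in the space of marked lattices: nilsystems}\label{sec:nil}

Call a function on $\cX$ \emph{elementary} if it has the form
\begin{equation}\label{eq:elementary}
F(L,\eta)=\sum_{p_1,\dots,p_s\in L}\kappa(L;p_1,\dots,p_s)\prod_{i=1}^sf_i(\eta(p_i)).
\end{equation}
Here $s\ge0$, the $f_i$ are bounded measurable functions on $\Omega$, and $\kappa$ is continuous and compactly supported on the space of lattices with $s$ distinct non-zero vectors. The functions $f_0(\eta(0))F(L,\eta)$ with continuous $f_0,\dots,f_s$ span a dense subspace of $C_0(\cX)$. This follows from the Stone--Weierstrass theorem in local trivializations of the bundle.

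Let $\cZ$ be the $\sigma$-algebra generated by the Host--Kra factors $\cZ_t$ of $(\Omega,\nu,T)$. The structure theorem states that each $\cZ_t$ is an inverse limit of nilsystems, that is, of actions by translations on nilmanifolds \cite{HK,Zi}. For $\Z^d$-actions see \cite{CS} and \cite[Theorem 1.1]{JM}. All Host--Kra seminorms of $f$ vanish when $\E(f|\cZ)=0$. By (c), $\theta$ is $\cZ$-measurable.

\begin{prop}\label{prop:nil}
Let $\varpi\colon\Omega\to\sN/\Delta$ be a factor map onto a nilsystem. Let $F$ be elementary with $f_i=(\vartheta_i\circ\theta)(\Phi_i\circ\varpi)$, where $\vartheta_i\in C_c((0,1)^m)$ and $\Phi_i\in C(\sN/\Delta)$. Then $P_r^\omega F$ converges for almost every $\omega$. The limit is $\cZ$-measurable, does not depend on $\lambda$, and is unchanged when $F$ is translated by an element of $G_0$. Moreover, the random lattices $\cL K(v)D_r$ converge in distribution.
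\end{prop}

\begin{proof}
By embedding the nilmanifold in a larger one \cite[Section 1.11]{Le}, we may assume that $\sN$ is connected and simply connected, and that the generators of $\Z^d$ act on the image of $\varpi$ by elements $t_1,\dots,t_d\in\sN$. Write $\varpi(\omega)=t_0\Delta$. Extend $k$ linearly, and put $\gamma(p)=t_1^{k_1(p)}\cdots t_d^{k_d(p)}t_0$. Then, for every $p\in\cL$, the value of $f_i$ on the mark of $p$ is
\[
\vartheta_i\big(\theta(\omega)+w(p)\big)\,\Phi_i\big(\gamma(p)\Delta\big).
\]
The polynomial maps $\R^n\to\sN$ adapted to the lower central series form a nilpotent Lie group $\Poly(\R^n,\sN)$, which contains $\gamma$. By Taylor expansion, those that take $\Z^n$ into $\Delta$ form a cocompact lattice $\Poly(\Z^n,\Delta)$; see \cite{GT,GTZ}. Hence the pairs $(L,\gamma\Poly(L,\Delta))$ form a homogeneous space of finite volume, namely the quotient of $\SL(n,\R)\ltimes\Poly(\R^n,\sN)$ by $\SL(n,\Z)\ltimes\Poly(\Z^n,\Delta)$. For fixed $\omega$ we have $F(\Xi(\omega)g)=\widetilde F(\zeta g)$ for $g\in G_0$, where $\zeta$ is a point of this space and $\widetilde F$ is continuous with compact support.

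Let $U_\beta\in G_0$ be the shear $(x,y)\mapsto(x,y+x\beta)$, $\beta\in\R^{d-1}$. By Ratner's theorem \cite{Ra}, $\overline{\zeta G_0}$ carries a homogeneous $G_0$-invariant probability measure. By Shah's theorem \cite[Theorem 1.4]{Sh}, $\zeta U_\beta D_r$ converges in distribution to this measure whenever $\beta$ has an absolutely continuous law. For $x(v)\ne0$ write $K(v)=U_{\beta(v)}g(v)$ with $\beta(v)=-y(v)/x(v)$. Then $D_r^{-1}g(v)D_r$ converges in $G_0$, locally uniformly in $v$. Partitioning $\Sph$ into small pieces and using the $G_0$-invariance, we see that $\zeta K(v)D_r$ has the same limit; cf.\ \cite[Section 5]{MS1}. All assertions follow.
\end{proof}

\section{Shear-invariant random marked lattices}\label{sec:shear}

Let $\Lambda$ be a random affine lattice of covolume one in $\R^n$, with marks in a compact metric space. We assume that its law is invariant under the shears $U_\beta$ and under translations in the $y$-direction. Let $\Lambda^\circ$ be the affine lattice without its marks, and put $L=\Lambda^\circ-\Lambda^\circ$. Fix a bounded open box $B\subset\R\times\R^m$, and let $\Lambda_B$ be the set of $p\in\Lambda^\circ$ with $(x(p),w(p))\in B$. We assume that
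\begin{equation}\label{eq:hyp}
\E\,\#\{p\in\Lambda_B:|y(p)|\le1\}<\infty,\qquad x(v)\ne0\text{ for all }v\in L\setminus\{0\}\text{ almost surely}.
\end{equation}

A \emph{field} is a bounded measurable real function $\phi(p)=\phi(\Lambda,p)$ that vanishes for $p\notin\Lambda_B$ and is unchanged when $\Lambda$ and $p$ are translated together in the $y$-direction. Its mean
\[
\langle\phi\rangle=\E\sum_{y(p)\in[0,1)^{d-1}}\phi(p)
\]
is its integral against a finite Palm measure. The shears preserve this measure, and we call a field \emph{invariant} if they fix it. Put
\[
\Lambda(X)=\{p\in\Lambda_B:|y(p)|\le X\},\qquad\|\phi\|_X=X^{1-d}\sum_{p\in\Lambda(X)}|\phi(p)|.
\]
Then $\E\|\phi\|_X\asymp\langle|\phi|\rangle$. The variables $X^{1-d}\#\Lambda(X)$, $X\ge1$, are uniformly integrable, and they are bounded when $L$ stays in a compact set.

An invariant field $h$ is \emph{uniform} if, almost surely,
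\begin{equation}\label{eq:uniform}
\E\Big[\prod_{p\in F}h(p)\,\Big|\,\Lambda^\circ\Big]=0\quad\text{for all finite non-empty collinear sets }F\subset\Lambda^\circ.
\end{equation}
Since $L$ and $p$ determine $\Lambda^\circ$, an equivalent condition is that
\begin{equation}\label{eq:uniform2}
\Big\langle b(x(p),w(p))\sum_{v\in L}c(L,v)\prod_{i\in S}h(p+iv)\Big\rangle=0
\end{equation}
for all finite $S\subset\Z$ containing $0$, all $b\in C_c(B)$, and all continuous $c$ with compact support in $\{(L,v):v\in L,\ x(v)\ne0\}$. The aim of this section is to show that the collinear correlations control all others.

\begin{theorem}\label{thm:rigid}
Let $I_0,\dots,I_s$ be disjoint compact intervals. Let $\kappa(L;p_0,\dots,p_s)$ be bounded, measurable and invariant under translations in the $y$-direction. Suppose that $\kappa$ vanishes unless $L$ lies in a fixed compact set, $x(p_i)\in I_i$, and $|y(p_i)-y(p_j)|\le R$ for all $i,j$. If $\phi_0,\dots,\phi_s$ are invariant fields and one of them is uniform, then
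\begin{equation}\label{eq:form}
\E\sum_{\substack{p_0,\dots,p_s\in\Lambda_B\\y(p_0)\in[0,1)^{d-1}}}\kappa(L;p_0,\dots,p_s)\prod_{i=0}^s\phi_i(p_i)=0.
\end{equation}
\end{theorem}

The proof needs four lemmas. Say that a field $\phi$ is \emph{$\eps$-compressible} if there is a $C$ with the following property. For all large $X$ there is a list of at most $X^C$ functions $\varphi_j$ on $\Lambda(X)$, depending only on $\Lambda^\circ$, such that
\[
\E\min_j\|\phi-\varphi_j\|_X\le\eps.
\]
By truncation we may take $|\varphi_j|\le\sup|\phi|$. An invariant field is \emph{structured} if it is $\eps$-compressible for every $\eps>0$. The structured fields form an algebra, which contains all bounded functions of $(x(p),w(p))$ and is closed under bounded limits. They are therefore exactly the fields that are measurable with respect to a certain $\sigma$-algebra $\cN$. We write $\E(\,\cdot\,|\cN)$ for conditional expectation under the Palm measure.

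\begin{lemma}\label{lem:noise}
Let $|h|,|\phi|\le1$. If $h$ is uniform and $\phi$ is $\eps$-compressible, then $|\langle h\phi\rangle|\ll_d\eps$. In particular, $\E(h|\cN)=0$.
\end{lemma}

\begin{proof}
It suffices to show that $\E\max_j|\sum_{\Lambda(X)}h\varphi_j|=o(X^{d-1})$. Put $\ell=\lceil(\log X)^2\rceil$. By Minkowski's theorem there is a vector $v\in L\setminus\{0\}$ with $|x(v)|,|w(v)|\le\ell^{-2}$ and $|y(v)|\le\ell^{O(1)}$. Cut $\Lambda(X)$ into disjoint progressions of length $\ell$ and difference $v$, leaving over only points $p$ with $p+\ell v\notin\Lambda(X)$. For these points, either $(x,w)$ is within $O(1/\ell)$ of $\partial B$, or $|y|\ge X-\ell^{O(1)}$. As $B$ is open, their expected number is $o(X^{d-1})$.

Let $F$ be one of the progressions. We have $e^{tu}\le\cosh t+u\sinh t$ for $|u|\le1$. Expanding the product and using \eqref{eq:uniform}, we get
\[
\E\Big[\exp\Big(t\sum_Fh\varphi_j\Big)\,\Big|\,\Lambda^\circ\Big]\le(\cosh t)^\ell\le e^{\ell t^2/2}.
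\]
Hence $\E[\max_j|\sum_Fh\varphi_j|\mid\Lambda^\circ]\le\sqrt{2\ell\log(2X^C)}=o(\ell)$. Now sum over $F$.
\end{proof}

For the converse we pass to a cyclic group. Suppose that a symmetric convex set contains fewer than $N$ points of $L$, where $N$ is prime. None of its non-zero lattice points lies in $NL$, so a random homomorphism $L\to\Z/N\Z$ annihilates each of them with probability $1/N$. Thus some homomorphism annihilates none of them. We call it a \emph{cyclic model} of the set.

Let $S'\subset\Z\setminus\{0\}$ be finite, and consider the functions
\begin{equation}\label{eq:dual}
D(p)=\frac1N\sum_{v\in\Z/N\Z}c(v)\prod_{i\in S'}g_i(p+iv),\qquad|c|,|g_i|\le1.
\end{equation}
For large primes $N$, the forms $v$, $p$ and $p+iv$ are pairwise independent. The generalized von Neumann inequality \cite{GT} therefore bounds the correlations of $D$ by a Gowers norm:
\begin{equation}\label{eq:gvn}
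\Big|\frac1N\sum_pD(p)g(p)\Big|\le\|g\|_{U^t},\qquad t=|S'|+2.
\end{equation}
The next lemma is a standard consequence of the inverse theorem; cf.\ \cite{Go}.

\begin{lemma}\label{lem:dual}
For fixed $S'$ and $\eps$, there is a list of $N^{O(1)}$ functions that approximates every function \eqref{eq:dual} to within $2\eps$ in the normalized $L^1$-norm.
\end{lemma}

\begin{proof}
Suppose that $|g|\le1$ and $\|g\|_{U^t}\ge\eps$. Split $\Z/N\Z$ into four intervals of nearly equal length. By the inverse theorem \cite{GTZ}, on one of them $g$ has correlation $\gg_\eps1$ with a sequence $\Phi(\gamma(p)\Delta)$. Here $\sN/\Delta$ belongs to a finite set of nilmanifolds, $\Phi$ has bounded Lipschitz norm, and $\gamma\in\Poly(\R,\sN)$. Modulo $\Poly(\Z,\Delta)$ we may take $\gamma$ in a compact set. A perturbation of $\gamma$ of size $N^{-C}$, with $C$ large, changes the sequence by $o(1)$. So there is a symmetric set $\mathcal F$ of $N^{O(1)}$ real functions, bounded by $1$, such that
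\[
\frac1N\sum Dg\le\eps+C_1\max_{\varphi\in\mathcal F}\frac1N\sum\varphi g\qquad\text{for all }|g|\le1.
\]
By the minimax theorem, $D$ is within $\eps$ of $C_1$ times a convex combination of elements of $\mathcal F$. By random sampling, this combination is within $\eps/C_1$ of an average of $O(1)$ elements of $\mathcal F$.
\end{proof}

\begin{lemma}\label{lem:converse}
An invariant field $h$ with $\E(h|\cN)=0$ is uniform.
\end{lemma}

\begin{proof}
With $S$ and $c$ as in \eqref{eq:uniform2}, put $G(p)=\sum_vc(L,v)\prod_{i\in S\setminus\{0\}}h(p+iv)$ for $p\in\Lambda_B$. Let $D$ be the projection of $G$ onto the invariant fields. The left side of \eqref{eq:uniform2} equals $\langle bhD\rangle$, so it suffices to show that $D$ is structured.

By the mean ergodic theorem, $D$ is the $L^1$-limit of the averages $D_X$ of $G\circ U_\beta$ over $|\beta|\le X$. Since $h$ is invariant,
\[
D_X(p)=\sum_{v\in L}c_X(v)\prod_{i\in S\setminus\{0\}}h(p+iv),
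\]
where $c_X(v)$ is the average of $c(LU_\beta,vU_\beta)$. On the support of $c$, $|x(v)|$ is bounded below. Hence $c_X(v)\ll X^{1-d}$, and $c_X(v)=0$ unless $|x(v)|,|w(v)|\ll1$ and $|y(v)|\ll X$.

For $p\in\Lambda(X)$, the differences of all the points and of all the vectors in this sum lie in a convex set of the same shape. If $L$ is in a compact set, that convex set has a cyclic model with $N\asymp X^{d-1}$. In this model $D_X$ agrees on $\Lambda(X)$ with a bounded multiple of a function \eqref{eq:dual}, and Lemma \ref{lem:dual} supplies the required list. By uniform integrability, the lattices outside a large compact set contribute arbitrarily little.
\end{proof}

We now count the approximate solutions of a non-linear equation. Let $\kappa$ be as in Theorem \ref{thm:rigid}, with $s\ge1$. We may assume that $I_0<\dots<I_s$ lie in $[-R,R]$ and are separated by gaps of length at least $\gamma>0$. Fix $J\subset\{0,\dots,s\}$ and $M>0$. Call $p$ \emph{free} if $x(p)\in I_i$ for some $i\in J$, and put
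\[
\Psi_p(t,\psi)=\begin{cases}\tanh(Mt+\psi)&\text{if $p$ is free},\\ \psi&\text{otherwise}.\end{cases}
\]
For a ball $\fb\subset\R^{d-1}$ and a function $u\colon\Lambda_B\to[-1,1]$, define
\begin{equation}\label{eq:Db}
D_\fb u(p)=\frac1{|\fb|}\int_\fb\ \sum_{\tau\ni p}\kappa(LU_\beta;\tau U_\beta)\prod_{q\in\tau\setminus\{p\}}u(q)\,d\beta,
\end{equation}
where $\tau$ runs over the $(s+1)$-tuples in $\Lambda_B$. In a non-zero term,
\begin{equation}\label{eq:reach}
|y(q)-y(p)+(x(q)-x(p))\beta|\le R.
\end{equation}
Two distinct points of $\tau$ therefore confine $\beta$ to a ball of radius $R/\gamma$. For each $\beta$, a point lies in boundedly many tuples that contribute. Hence
\begin{equation}\label{eq:pairs}
\sum_{\tau\ni q,q'}\int_{\R^{d-1}}|\kappa(LU_\beta;\tau U_\beta)|\,d\beta\ll1\qquad(q\ne q').
\end{equation}

Call a ball \emph{admissible} if its radius is at least $X_0$ and its center is at most $A$ radii from the origin. The constant $A$ depends only on $\kappa$ and is determined in the next proof. The \emph{defect} of $u$ with respect to a function $\psi$ is
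\[
e(p)=\sup_{\fb\text{ admissible}}\big|u(p)-\Psi_p(D_\fb u(p),\psi(p))\big|.
\]
We write $\|\cdot\|_{c,\rho}$ for the analogue of $\|\cdot\|_\rho$ with the window centered at $y=c$.

\begin{lemma}\label{lem:solutions}
Let $\cK$ be a compact set of lattices, and let $\eps>0$ be sufficiently small in terms of $\cK$, $B$, $\kappa$ and $M$. For every $X_0$ there is a $C$ with the following property. Fix $\Lambda^\circ$ with $L\in\cK$, a function $\psi$, a center $c$ and a large $X$. Let $\cU$ be the set of $u\colon\Lambda_B\to[-1,1]$ whose defect satisfies
\begin{equation}\label{eq:defect}
\|e\|_{c,\rho}\le\eps^2\qquad(1\le\rho\le8X).
\end{equation}
Then $\cU$ is a union of at most $X^C$ sets of diameter at most $2^{d-1}\eps$ for $\|\cdot\|_{c,X}$.
\end{lemma}

\begin{proof}
We may take $c=0$. Throughout, $X_1\le\rho\le X$, where $X_1$ is large in terms of $X_0$ and $\kappa$. Implied constants depend only on $\cK$, $B$, $\kappa$ and $M$, unless indicated.

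\emph{Step 1: extension.} Let $u,u'\in\cU$ have defects $e,e'$, and put $\delta=u-u'$. We claim that
\begin{equation}\label{eq:extend}
\|\delta\|_{4\rho}\ll\|\delta\|_\rho+\eps^2.
\end{equation}
By \eqref{eq:pairs}, every admissible ball $\fb$ gives
\begin{equation}\label{eq:lip}
|\delta(p)|\ll\frac1{|\fb|}\sum_q|\delta(q)|+e(p)+e'(p),
\end{equation}
where $q$ runs over the points that occur in \eqref{eq:Db}. Let $\sigma>0$ be small in terms of $R$ and $\gamma$, and put $\rho_i=(1+\sigma^{i+1})\rho$. Given $p$ with $x(p)\in I_i$ and $|y(p)|\le\rho_i$, let $\fb$ have center $3\gamma^{-1}\sigma^{i+1}y(p)$ and radius $\sigma^{s+2}\rho$. This ball is admissible if $A=6\gamma^{-1}\sigma^{-s-1}$. By \eqref{eq:reach},
\[
|y(q)|\le\big(1-3\gamma^{-1}\sigma^{i+1}(x(q)-x(p))\big)\rho_i+\sigma^{i+1}\rho.
\]
Suppose that $x(q)\in I_j$. If $j>i$, the right side is at most $\rho$. If $j<i$, it is at most $(1+\sigma^i)\rho\le\rho_j$. So \eqref{eq:lip} and induction on $i$ show that the sum of $|\delta(p)|$ over these $p$ is $O(\rho^{d-1}(\|\delta\|_\rho+\eps^2))$. If $x(p)$ lies in no $I_i$, then $|\delta(p)|\le e(p)+e'(p)$. Thus $\|\delta\|_{\rho_s}\ll\|\delta\|_\rho+\eps^2$, and a bounded number of iterations gives \eqref{eq:extend}.

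\emph{Step 2: contraction.} Let $\cU'\subset\cU$ have diameter at most $\eps$ for $\|\cdot\|_\rho$. Fix $u_0\in\cU'$, and put $\delta=u-u_0$ for $u\in\cU'$. By Step 1, $\|\delta\|_{4\rho}\ll\eps$. Let $\fb$ be the ball of radius $\rho/(2R)$ about $0$. For $p\in\Lambda(2\rho)$, only points of $\Lambda(4\rho)$ occur in \eqref{eq:Db}.

By \eqref{eq:pairs}, the difference $D_\fb u-D_\fb u_0$ is $O(\eps)$ at each point of $\Lambda(2\rho)$. Its linear part in $\delta$ is given by a matrix with entries $O(\rho^{1-d})$. The remainder is bounded by terms that contain a product $|\delta(q)\delta(q')|$ with $q\ne q'$. By \eqref{eq:pairs} again, its $\|\cdot\|_{2\rho}$-norm is $O(\|\delta\|_{4\rho}^2)$. Taylor expansion of $\Psi_p$ now gives
\[
\|\delta-\mathsf K\delta\|_{2\rho}\ll\eps^2,
\]
where the matrix $\mathsf K$ does not depend on $u$, has $O(\rho^{d-1})$ rows and columns, and has entries $O(\rho^{1-d})$.

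The Hilbert--Schmidt norm of $\mathsf K$ is bounded. So $\mathsf K$ is within $\eps^2$ in operator norm of a matrix of rank $O(\eps^{-4})$. Since $|\delta|\le2$, the functions $\mathsf K\delta$ fall into $O_\eps(1)$ classes of diameter $O(\eps^2)$ in the normalized $L^2$-norm, and hence for $\|\cdot\|_{2\rho}$. For small $\eps$, it follows that $\cU'$ splits into $O_\eps(1)$ sets of diameter at most $\eps$ for $\|\cdot\|_{2\rho}$.

Finally, $\Lambda(X_1)$ has boundedly many points, so $O_{\eps,X_1}(1)$ sets suffice at the scale $\rho=X_1$. Apply Step 2 until $X\le\rho<2X$. This takes $O(\log X)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The case $s=0$ follows from \eqref{eq:uniform}, so let $s\ge1$. By translation invariance, it does not matter which $p_i$ is confined in \eqref{eq:form}. We may therefore order the intervals.

Split each $\phi_i$ into $\E(\phi_i|\cN)$ and a remainder. By Lemma \ref{lem:noise}, the first part vanishes for at least one $i$. We may thus assume that $|\phi_i|\le1$, that $\E(\phi_i|\cN)=0$ for $i$ in a non-empty set $J$, and that the other $\phi_i$ are structured. Put $u_1=\sum_i\phi_i1_{\{x\in I_i\}}$.

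Let $\mathcal M$ be the convex set of invariant fields $u$ such that $|u|\le1$, $u=u_1$ at the points that are not free, and the free part $h=u1_{\mathrm{free}}$ satisfies $\E(h|\cN)=0$. Let $\cA(u)$ be the left side of \eqref{eq:form} with every $\phi_i$ replaced by $u$. Suppose that $\cA(u_1)\ne0$. After changing the sign of $\kappa$, we have $\cA(u_1)>0$.

Put $V(t)=\int_0^t\operatorname{artanh}$, so that $0\le V\le\log2$ on $[-1,1]$ and $V''\ge1$. Fix $M$ so large that
\[
\Phi(u)=M\cA(u)-\langle V(h)\rangle
\]
has a positive supremum on $\mathcal M$. Since $|\cA(u)|\ll\langle|h|\rangle$, there is a $c_0>0$ such that
\begin{equation}\label{eq:lower}
\langle h^2\rangle\ge c_0\qquad\text{whenever }\Phi(u)\ge\tfrac12\sup\Phi.
\end{equation}

We first show that near-maximizers have small defect. For $u\in\mathcal M$, let $D$ be the projection onto the invariant fields of the field $\sum_{\tau\ni p}\kappa(L;\tau)\prod_{q\in\tau\setminus\{p\}}u(q)$. By monotonicity, there is a bounded $\cN$-measurable $\psi$ with $\E(\tanh(MD+\psi)|\cN)=0$ at the free points. Set $\psi=u$ at the other points. Then $u^*=\Psi(D,\psi)$ belongs to $\mathcal M$. Put $\delta=u^*-u$. For $0\le t\le1$,
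\[
\cA(u+t\delta)=\cA(u)+t\langle D\delta\rangle+O\big(t^2\langle\delta^2\rangle\big).
\]
Since $\langle\psi\delta\rangle=0$, we have $M\langle D\delta\rangle=\langle V'(u^*)\delta\,1_{\mathrm{free}}\rangle$. At the free points, convexity gives
\[
V(u+t\delta)-V(u)\le t\big(V(u^*)-V(u)\big)\le t\big(V'(u^*)\delta-\tfrac12\delta^2\big).
\]
Therefore
\[
\Phi(u+t\delta)-\Phi(u)\ge\big(\tfrac t2-O(t^2)\big)\langle\delta^2\rangle,
\]
and so $\langle\delta^2\rangle\to0$ as $\Phi(u)\to\sup\Phi$. By the pointwise ergodic theorem for the shears, $D_\fb u\to D$ almost everywhere as $X_0\to\infty$, uniformly over admissible balls. Hence, for any $\eps_2>0$, we can choose $u$ satisfying \eqref{eq:lower}, and then $X_0$, so that the defect of $u$ with respect to $\psi$ has mean at most $\eps_2$.

We next show that such a $u$ is compressible. Let $\eps_1>0$. Choose a compact set $\cK$ with $\E[X^{1-d}\#\Lambda(X);L\notin\cK]\le\eps_1$ for all $X\ge1$. Then choose $\eps\le\eps_1$ as in Lemma \ref{lem:solutions}, then a very small $\eps_2$, and finally $u$ and $X_0$.

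Since $\psi$ is structured, there is a list of $X^{O(1)}$ functions whose best member $\psi'$ satisfies $\E\|\psi-\psi'\|_{20X}\le\eps_2$. The defect $e$ of $u$ with respect to $\psi'$ then satisfies $\E\|e\|_{20X}\ll\eps_2$. Apply the Hardy--Littlewood maximal inequality to the measure on $\R^{d-1}$ with mass $e(p)$ at $y(p)$, $p\in\Lambda(20X)$. Outside an event of probability $O(\eps_2/\eps^2)$, it yields a point $c\in\Z^{d-1}$ with $|c|\le X$ such that \eqref{eq:defect} holds with $2X$ in place of $X$. There are $X^{O(1)}$ choices of $(\psi',c)$. For each of them, take one function from each of the sets in Lemma \ref{lem:solutions}. If $\eps_2$ is small enough, the resulting list shows that $u$ is $O_d(\eps_1)$-compressible.

By Lemma \ref{lem:converse}, $h$ is uniform. So Lemma \ref{lem:noise} gives
\[
c_0\le\langle h^2\rangle=\langle hu\rangle\ll_d\eps_1.
\]
This is a contradiction, since $c_0$ does not depend on $\eps_1$.
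\end{proof}

\section{Spherical averages in the space of marked lattices: ergodic markings}\label{sec:main}

We return to the setting of Section \ref{sec:setting}.

\begin{maintheorem}\label{thm:main}
For every marked model set there is a measurable family $(\mu_\omega)$ of $G_0$-invariant probability measures on $\cX$ such that, for every bounded continuous $F$ and every absolutely continuous $\lambda$,
\begin{equation}
P_r^\omega F-\mu_\omega F\to0\qquad(r\to0)
\end{equation}
in density, and hence in $L^1(\nu)$. These measures have the following properties.
\begin{enumerate}
\item[(i)] Under $\mu_\omega$ the origin has the mark $\omega$. The joint law of the lattice and the other marks is a $\cZ$-measurable function of $\omega$.
\item[(ii)] Given the lattice, its sites, and the images of their marks in the factor $\cZ$, the marks of the non-zero sites are independent. Each has the conditional law of $\nu$ given its image.
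\end{enumerate}
\end{maintheorem}

If $m=0$ and $T$ is weakly mixing, then $\cZ$ is trivial. The limit is then a Haar-distributed lattice with independent marks, as in \cite{MV}. The theorem will follow from Proposition \ref{prop:nil} and the next statement.

\begin{prop}\label{prop:char}
Let $F$ be elementary, and suppose that $\E(f_j|\cZ)=0$ for some $j$. Then $P_r^\omega F\to0$ in density.
\end{prop}

We need the usual comparison between Gowers norms and Host--Kra seminorms.

\begin{lemma}\label{lem:gowers}
Let $f$ be bounded and real with $\E(f|\cZ)=0$. For almost every $\omega$ and every $t$, the normalized $U^t$-norm of $l\mapsto f(T^l\omega)$ on $[-N,N]^d\cap\Z^d$ tends to zero as $N\to\infty$.
\end{lemma}

\begin{proof}
Extend this function by zero to a function $g$ on $(\Z/5N\Z)^d$. Then $\|g\|_{U^t}^{2^t}$ is the average of $\prod_{\epsilon\in\{0,1\}^t}g(l+\sum_i\epsilon_ih_i)$ over $l,h_1,\dots,h_t$. Fix all $h_i$ except $h_j$. The average over $l$ and $h_j$ is then the square of a mean. By the Cauchy--Schwarz inequality, it does not decrease if $h_j$ is instead distributed as the difference of two independent uniform points of $\{1,\dots,H_j\}^d$. Make this replacement for each $j$ in turn, and let $N\to\infty$. By the ergodic theorem, the resulting upper bound is a constant times the average of $\int\prod_\epsilon f\circ T^{\sum\epsilon_ih_i}\,d\nu$. As $H_1,\dots,H_t\to\infty$ in turn, this average tends to the $2^t$-th power of a Host--Kra seminorm of $f$, which is zero.
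\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:char}]
Since $F$ is bounded, we may assume that $\lambda$ is uniform on a closed cap on which $K$ is smooth. We may also assume that the $f_i$ are real and bounded by $1$. Apply Lemma \ref{lem:count}(i) to the $p_i$ and their differences, and use a partition of unity. This reduces us to the case in which $\kappa$ confines $0,x(p_1),\dots,x(p_s)$ to disjoint compact intervals.

Fix a typical $\omega$ and $R\ge1$. Let $g_0(p)$ be the sign of $P_r^{T^p\omega}F$ at the sites with $|\pi(p)|\le Rr^{1-d}$. For $i\ge1$, let $g_i(p)=f_i(T^p\omega)$ at the sites with $|k(p)|_\infty\le R'r^{1-d}$, where $R'$ is large in terms of $R$ and $\kappa$. Set these functions equal to zero elsewhere on $\cL$. We must show that
\begin{equation}\label{eq:target}
r^{d(d-1)}\sum_{p\in\cS(\omega)}g_0(p)P_r^{T^p\omega}F\to0.
\end{equation}

Let $B$ be a large open box. Let $Q$ be uniform in a ball of radius $R''r^{1-d}$ about the origin, with $R''$ large in terms of $R'$ and $B$. Let $v$ be independent of $Q$ with law $\lambda$. Consider the random affine lattice
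\[
\Lambda_r=(\cL-(Q,0))K(v)D_r,
\]
marked by $(g_0,\dots,g_s)$. By Proposition \ref{prop:nil}, this family is tight. Let $\Lambda$ be its limit along any sequence $r\to0$ for which a limit exists.

A translation of $\Lambda_r$ in the $y$-direction amounts to moving $Q$ by $O(r)$. If $v'$ is the unit vector in the direction $(1,-r^d\beta)K(v)^{-1}$, then
\[
K(v')D_r=K(v)D_r\,(U_\beta+o(1)).
\]
Both substitutions change the law of $(Q,v)$ by $o(1)$ in total variation. So $\Lambda$ has the invariance required in Section \ref{sec:shear}. The first part of \eqref{eq:hyp} holds because the points of $\cL$ with bounded $w$ have bounded density. The second part follows from Lemma \ref{lem:count}(i). The marks of $\Lambda$ define invariant fields $\phi_0,\dots,\phi_s$.

Let $\chi\in C_c(\R^d)$ have integral one and small support near $0$. Integrating over $Q$ shows that the left side of \eqref{eq:target} is a constant times
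\[
\E\sum_{p_0,\dots,p_s\in\Lambda_r}\chi(\pi(p_0))\,\kappa(L;p_1-p_0,\dots,p_s-p_0)\prod_{i=0}^sg_i(p_i).
\]
This is the expectation of a bounded continuous function of $\Lambda_r$, and its limit has the form \eqref{eq:form}. By Theorem \ref{thm:rigid}, it remains to show that $\phi_j$ is uniform.

For this it suffices to check \eqref{eq:uniform2} for the mark itself, not truncated to $\Lambda_B$. Integrating over $Q$ again, we see that the left side is a constant times the limit of
\begin{equation}\label{eq:lines}
r^{d(d-1)}\sum_{q\in\cL}c_r(q)\sum_{p\in\cL}\bar b(w(p))\prod_{i\in S}g_j(p+iq).
\end{equation}
Here $\bar b(w)=\int b(x,w)\,dx$, and $c_r(q)$ is the $\lambda$-average of $c(\cL K(v)D_r,qK(v)D_r)$. This average vanishes unless $|\pi(q)|\asymp r^{1-d}$ and $|w(q)|\ll1$. By Lemma \ref{lem:count}(i), it is $O(r^{d(d-1)})$. Pass to a cyclic model with $N\asymp r^{-d(d-1)}$ that is injective on the sums of any two of the points involved. By \eqref{eq:gvn}, the expression \eqref{eq:lines} is $O(\|(\bar b\circ w)g_j\|_{U^t})$.

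On the sites, $w(p)=\theta(T^p\omega)-\theta(\omega)$. By uniform approximation of $\bar b$, it suffices to bound the Gowers norm of the restriction of $g_j$ to the sites at which $\theta(T^p\omega)$ lies in a rational cube of side less than $\frac12$. For such sites, $p_1+p_2=p_3+p_4$ holds if and only if the same relation holds for the $k(p_i)$. Indeed, the kernel of $k$ has no non-zero vector with $|w|_\infty<1$. The norm is thus comparable to the one in Lemma \ref{lem:gowers}, with $f$ equal to $f_j$ times an indicator function of $\theta$. Since $\theta$ is $\cZ$-measurable, $\E(f|\cZ)=0$, and the norm tends to zero.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:main}]
Let $F$ be elementary. By Proposition \ref{prop:char}, we may replace each $f_i$ by $\E(f_i|\cZ)$. By the structure theorem, these functions are bounded $L^1$-limits of functions of the type in Proposition \ref{prop:nil}. By Lemma \ref{lem:count}, replacing $f_i$ by $f_i'$ changes $P_r^\omega F$ by a family $(g_r)$ with $\dens(g_r)\ll\|f_i-f_i'\|_1$. The limits in Proposition \ref{prop:nil} therefore form a Cauchy sequence in $L^1(\nu)$, and $P_r^\omega F$ converges in density to a $\cZ$-measurable function $\bar F(\omega)$. This function does not depend on $\lambda$, and is unchanged when $F$ is translated by $G_0$.

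Take a countable dense family of test functions in $C_0(\cX)$, and a sequence $r\to0$ along which their averages converge almost everywhere. The lattices $\cL K(v)D_r$ are tight, so we obtain $G_0$-invariant probability measures $\mu_\omega$. The convergence in density extends to all bounded continuous $F$ by tightness and uniform approximation. Lemma \ref{lem:count} gives
\begin{equation}\label{eq:intensity}
\int_\Omega\int_\cX\sum_{p\in L\cap Z_b,\ p\ne0}|f(\eta(p))|\,d\mu_\omega\,d\nu(\omega)\ll_b\|f\|_1,
\end{equation}
first for continuous $f$ and then for measurable $f$. Hence $\mu_\omega F=\bar F(\omega)$ for all elementary $F$. This proves (i). Property (ii) expresses the fact that $\bar F$ is unchanged when each $f_i$ is replaced by $\E(f_i|\cZ)$.
\end{proof}

\section{The Boltzmann--Grad limit of the Lorentz gas}\label{sec:lorentz}

Center a ball of radius $r$ at each point of $\cP_r(\omega)$. For small $r$ the balls are disjoint. A particle moves with unit speed and is reflected specularly. We measure length and time in units of $r^{1-d}$. In these units, let $(Q_0,v_0)$ be the initial condition, $\xi_j$ the length of the $j$th flight, and $v_j$ the velocity after the $j$th collision.

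We first describe the limit. A \emph{state} is a triple $(\omega,\zeta,v)\in\Omega\times\R^d\times\Sph$. It represents a particle that leaves a site with mark $\omega$, from the relative position $r\zeta$, with velocity $v$. Sample $(L,\eta)$ from $\mu_\omega$. To each $p\in L\setminus\{0\}$ with $a(\eta(p))=1$, assign the impact parameter
\begin{equation}\label{eq:impact}
b_p=y\big((\zeta-z(\eta(p)))K(v)\big)-y(p).
\end{equation}
If $|b_p|<1$, the normal at the point of impact and the outgoing data are
\begin{equation}\label{eq:outgoing}
n_p=\big(-\sqrt{1-|b_p|^2},\,b_p\big)K(v)^{-1},\qquad v_p=v-2(v\cdot n_p)n_p,\qquad\zeta_p=z(\eta(p))+n_p.
\end{equation}
Among these $p$, select the one with the least $x(p)>0$. The flight has length $x(p)$, and the next state is $(\eta(p),\zeta_p,v_p)$. This defines a Markov chain, which is killed if there is no such $p$.

The first flight is the residual part of a flight in equilibrium. Given $v_0$, start the chain at
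\begin{equation}\label{eq:start}
\Big(\omega,\ z(\omega)+\big(\sqrt{1-|b|^2},\,b\big)K(v_0)^{-1},\ v_0\Big)
\end{equation}
with weight $a(\omega)\,\nu(d\omega)\,db$, where $|b|<1$. If its first flight has length $\tau$, choose $s$ with weight $1_{(0,\tau)}(s)\,ds$, and put $\xi_1=\tau-s$. The proof will show that these weights have total mass one, and that the chain is almost surely never killed.

\begin{theorem}\label{thm:lorentz}
For every marked model set, and all $a$ and $z$ as in Section \ref{sec:setting}, the following holds for $\nu$-almost every $\omega$. For every absolutely continuous law of $(Q_0,v_0)$, the sequence $(Q_0,v_0,\xi_1,v_1,\xi_2,v_2,\dots)$ converges in distribution, as $r\to0$, to the sequence just described. The trajectory converges in distribution, uniformly on bounded time intervals, to the corresponding random flight.
\end{theorem}

As in \cite{MS2,MS4}, the proof follows beams of particles from one scatterer to the next. Fix Lipschitz functions $h_1,\dots,h_j$ with compact support in $(0,\infty)\times\Sph$. Let $H_r(\omega,\zeta,v)$ be the value of $\prod_ih_i(\xi_i,v_i)$ on the trajectory that starts from the unscaled position $r\zeta$ with velocity $v$. The scatterer at the site $0$ is ignored during the first flight. Let $H(\omega,\zeta,v)$ be the corresponding expectation for the Markov chain.

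Let $\cB_A$ be the compact set of \emph{beams} $(\zeta,\varphi)$, where $\zeta\colon\Sph\to\R^d$ and $\varphi\colon\Sph\to\R$ have supremum norms and Lipschitz constants at most $A$. Put
\[
I_r(\omega;\zeta,\varphi)=\int_\Sph\varphi(v)H_r(\omega,\zeta(v),v)\,dv,
\]
and define $I$ in the same way from $H$.

\begin{prop}\label{prop:beams}
For every $A$, we have $\sup_{\cB_A}|I_r-I|\to0$ in density, and $I(\omega;\cdot)$ is continuous on $\cB_A$ for almost every $\omega$.
\end{prop}

\begin{proof}
We use induction on $j$; the case $j=0$ is trivial. Primes denote the quantities formed from $h_2,\dots,h_j$. An error is measured by applying $\dens$ to its supremum over the beams. With an arbitrarily small error, we may assume that $\varphi$ vanishes on a fixed neighborhood of the singular point of $K$. Note that \eqref{eq:impact} and \eqref{eq:outgoing} are exact for $r>0$ when $(L,\eta)=\Xi(\omega)K(v)D_r$. The length of the flight is then $x(p)+O(r^d)$.

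\emph{Step 1: a continuous cutoff.} Let $0\le\chi\le1$ be Lipschitz, equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. Let $0\le\chi_0\le1$ be smooth and compactly supported on the space of lattices, and equal to $1$ on a large compact set. With $a_q=a(\eta(q))$, put
\[
\chi_p=\chi_0(L)\,a_p\big(1-\chi(1-|b_p|)\big)\prod_{q\ne0,p}\Big(1-a_q\,\chi(|b_q|-1)\,\chi(-x(q))\,\chi(x(q)-x(p))\Big).
\]
Consider flights with lengths near the support of $h_1$, and small $r$. If $\chi_p>0$, then $p$ is the first scatterer hit. Conversely, the first scatterer hit has $\chi_p=1$ unless one of three events occurs:
\begin{itemize}
\item $\chi_0(L)<1$;
\item some non-zero lattice vector in a fixed bounded set has $|x|\le2\delta$;
\item some site $q$ in that set has $|x(q)|>2\delta$ and $\big||b_q|-1\big|\le2\delta$.
\end{itemize}
The first event has small measure by tightness, and the second by Lemma \ref{lem:count}(i). For the third, let $q$ be a site of $\cL$ with $|\pi(q)|\gg\delta r^{1-d}$. Where $b_q$ is bounded, the map $v\mapsto b_q$ is locally a similarity of ratio $|\pi(q)|/r$, up to a relative error $o(1)$ in the Lipschitz norm. So $q$ contributes $O(\delta(r/|\pi(q)|)^{d-1})$, and the sum over $q$ is $O(\delta)$.

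The same three bounds hold for $\mu_\omega$. For the third, observe that $\mu_\omega$ is invariant under shears. The intensity measure of the non-zero marked sites, which is locally finite by Lemma \ref{lem:count}(i), is therefore invariant under translations in $y$.

Thus, up to an arbitrarily small error, $I_r$ equals
\begin{equation}\label{eq:J}
\sum_p\int_\Sph\varphi(v)\,\chi_p\,h_1(x(p),v_p)\,H_r'(\eta(p),\zeta_p,v_p)\,dv.
\end{equation}
Likewise $I$ equals the $\mu_\omega$-expectation of the same expression with $H'$ in place of $H_r'$. We now fix $\delta$ and $\chi_0$.

\emph{Step 2: the outgoing beam.} For $u\in\Sph$, put
\[
\zeta_{\omega,u}(v')=z(\omega)+\frac{v'-u}{\max(|v'-u|,\delta)}.
\]
Then $\zeta_p=\zeta_{\eta(p),v}(v_p)$ wherever $\chi_p>0$. Let $\rho_t(v',v'')$ be a symmetric Lipschitz Markov kernel on $\Sph$, supported on $|v'-v''|\le t$. Define
\[
\widetilde H(\omega,u,v')=I'\big(\omega;\zeta_{\omega,u},\rho_t(v',\cdot)\big).
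\]
By the induction hypothesis, $\widetilde H$ is continuous in $(u,v')$ for almost every $\omega$.

Index the terms of \eqref{eq:J} by the sites $p\in\cS(\omega)$. In the term of $p$, the direction $v$ is within $O(r^d)$ of $u_p=\pi(p)/|\pi(p)|$. Change variables from $v$ to $b_p$, and then to $v'=v_p$. The second change is a diffeomorphism with bounded derivatives, since $|b_p|\le1-\delta$. As $b_p$ varies, the lattice moves with bounded speed, so $\chi_p$ is Lipschitz in $v'$. The term is therefore
\[
\Big(\frac r{|\pi(p)|}\Big)^{d-1}\Big(I_r'\big(T^p\omega;\zeta^{(p)},\varphi^{(p)}\big)+o(1)\Big).
\]
Here $(\zeta^{(p)},\varphi^{(p)})\in\cB_{A'}$, with $A'$ independent of $r$, $t$, $p$, $\omega$ and the beam, and $\zeta^{(p)}=\zeta_{T^p\omega,u_p}+o(1)$ uniformly.

By the induction hypothesis and Lemma \ref{lem:count}(ii), we may replace $I_r'$ by $I'$. We may then replace $\zeta^{(p)}$ by $\zeta_{T^p\omega,u_p}$. Indeed, the modulus of continuity of $I'(\omega;\cdot)$ at distance $o(1)$ tends to zero almost everywhere, and hence in density. Since $\varphi^{(p)}$ is Lipschitz,
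\[
I'\big(T^p\omega;\zeta_{T^p\omega,u_p},\varphi^{(p)}\big)=\int_\Sph\varphi^{(p)}(v')\,\widetilde H(T^p\omega,u_p,v')\,dv'+O(A't).
\]
Undo the change of variables, and use the continuity of $\widetilde H$ in the same way to replace $u_p$ by $v$. We conclude that $H_r'(\eta(p),\zeta_p,v_p)$ may be replaced in \eqref{eq:J} by $\widetilde H(\eta(p),v,v_p)$, with an error $O(A't)$.

\emph{Step 3: passage to the limit.} Approximate the map $\omega\mapsto\widetilde H(\omega,\cdot,\cdot)\in C(\Sph\times\Sph)$ in $L^1(\nu)$ by a continuous map. The error is controlled by Lemma \ref{lem:count}(ii) for $r>0$, and by \eqref{eq:intensity} in the limit. The integrand of \eqref{eq:J}, summed over $p$, is now a continuous compactly supported function of $v$, $\zeta(v)$, $\varphi(v)$ and the marked lattice. Partition $\Sph$ into small pieces, and choose a finite net in $\cB_A$. Main Theorem \ref{thm:main} then shows that the expression converges in density, uniformly on $\cB_A$, to its $\mu_\omega$-expectation. This expectation is continuous in the beam.

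As $t\to0$, we have $\widetilde H(\omega',v,\cdot)\to H'(\omega',\zeta_{\omega',v}(\cdot),\cdot)$ in $L^1(\Sph)$. Under the intensity measure of $\mu_\omega$, the parameter $b_p$ is uniformly distributed given the mark. So $v_p$ has bounded density on the support of $\chi_p$. By dominated convergence, replacing $\widetilde H$ by $H'$ in the limit causes an error that tends to zero with $t$, uniformly in the beam. Together with Step 1, this proves the convergence. It also exhibits $I$ as a limit of continuous functions in the norm $\int\sup_{\cB_A}|\cdot|\,d\nu$, which proves the continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lorentz}]
It suffices to treat a countable dense family of continuous compactly supported initial densities $f$, and countably many test functions.

We begin with tightness. Let $(Q,v)$ be uniform in the product of a ball and $\Sph$. In macroscopic units, let $N$ count the scatterer centers in the cylinder of radius $r^d$ with axis $[Q,Q+\xi v]$. Let $\varrho$ be $\int a\,d\nu$ times the volume of the unit ball in $\R^{d-1}$. By \eqref{eq:ergodic}, $\E N\to\varrho\xi$.

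The cylinder contains two given points $P\ne P'$ with probability $r^{2d(d-1)}(W(P,P')+o(1))$, where $W$ is continuous off the diagonal. This probability is always $O(r^{2d(d-1)}|P-P'|^{1-d})$. As in Lemma \ref{lem:count}, the pairs at distance less than $\delta$ contribute $O(\delta)$ to $\E N(N-1)$. So, by \eqref{eq:ergodic}, the sum over pairs converges to the value it has for a constant density, which is $(\varrho\xi)^2$. By Chebyshev's inequality, the probability that $N=0$ is at most $(\varrho\xi)^{-1}+o(1)$.

The flow preserves Liouville measure. At any fixed time, the state of the particle therefore has a bounded density with bounded support, and the time to its next collision is tight. By induction, each $\xi_j$ is tight. The free path backwards from $(Q_0,v_0)$ is tight as well. Moreover, the intensity of the collisions in a bounded time interval is dominated by a constant times the measure $r^{d(d-1)}db\,dv$ on each of $O(r^{-d(d-1)})$ scatterers. The expected number of these collisions is thus bounded. By Lemma \ref{lem:count}(i), the expected number of those followed by a flight shorter than $\delta$ is $O(\delta)+o(1)$. The same bound holds for the probability that $\xi_1<\delta$. Hence the $\xi_j$ are tight in $(0,\infty)$, and the collision times do not accumulate in the limit.

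To identify the limit, describe $(Q_0,v_0)$ by the site $p$ of the preceding collision, the exit parameter $b$, the velocity $v=v_0$, and the time $s$ since that collision. In these coordinates, Liouville measure is $r^{d(d-1)}db\,dv\,ds$. By tightness, we may insert a continuous cutoff $\chi(s)$ equal to $1$ on a long interval. For a bounded continuous $h_0$, the expectation of $h_0(Q_0,v_0)\prod_{i\ge1}h_i(\xi_i,v_i)$ then becomes, up to $o(1)$,
\[
r^{d(d-1)}\sum_{p\in\cS(\omega)}a(T^p\omega)\int db\int dv\ G\big(r^{d-1}\pi(p),v,\tau,v_1\big)\prod_{i\ge2}h_i(\xi_i,v_i).
\]
Here $\tau$ is the length of the whole flight from $p$, and
\[
G(P,v,\tau,v_1)=\int_0^\tau\chi(s)\,(fh_0)(P+sv,v)\,h_1(\tau-s,v_1)\,ds.
\]
The function $G$ is continuous with compact support in $\R^d\times\Sph\times(0,\infty)\times\Sph$. Discard a small neighborhood of the singular point of $K$, and approximate $G$ uniformly by finite sums of products of Lipschitz functions of $P$, of $v$ and of $(\tau,v_1)$. Proposition \ref{prop:beams} applies to each product, with $\zeta$ as in \eqref{eq:start}, uniformly in $b$. By \eqref{eq:ergodic}, the sum over $p$ converges to an integral against $dP\,a\,d\nu$. Substituting $Q_0=P+sv$ and removing the cutoff gives the law described before the theorem. By tightness, this law has total mass one. Since the collision times do not accumulate, the convergence of the trajectory follows from the continuous mapping theorem.
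\end{proof}

\end{document}
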